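\documentclass[conference,10pt]{IEEEtran}
\usepackage{cite}
\usepackage[cmex10]{amsmath}
\usepackage{amssymb}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mmse}{\mathrm{mmse}}
\newcommand{\mse}{\mathrm{mse}}
\newcommand{\EP}{\mathrm{mse}_{\mathrm{EP}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\eps}{\varepsilon}
\newcommand{\phA}{\varphi_{\mathrm{A}}}
\newcommand{\phB}{\varphi_{\mathrm{B}}}
\newcommand{\sH}{\mathsf{H}}

\begin{document}
\title{Optimality of Expectation Propagation Among All Polynomial Estimators of Sublinear Degree for Unitarily Invariant Measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
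We study the recovery of an $N$-dimensional signal from noisy unitarily invariant measurements by estimators that are polynomials in the measurement vector. Their coefficients may depend on the measurement matrix in an arbitrary way. The main result is that, in the large system limit, almost surely no estimator of degree $o(N)$ has a smaller mean-square error than expectation propagation (EP). This holds for every product prior with identically distributed elements of finite variance, every bounded spectrum, and every positive noise level at which the error of EP does not jump, however many fixed points the state evolution has. For bounded priors the result is sharp. Polylogarithmic degree suffices to approach the error of EP, and degree $O(N)$ suffices to match the Bayes-optimal error at any larger noise level.
\end{abstract}

\section{Introduction}
Let a signal $x\in\K^{N}$, with $\K=\R$ or $\mathbb{C}$, be observed through $M\leq N$ noisy linear measurements
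\begin{equation}\label{system}
y=Ax+\sigma\beta^{-1/2}w .
\end{equation}
Here $\beta=\dim_{\R}\K$ and the real coordinates of $w$ are independent $\mathcal{N}(0,1)$ variables, so that the noise variance is $\sigma^{2}>0$. The variables $x$, $A$, and $w$ are independent. An estimator of $x$ is given $y$, $A$, and all the distributions involved. We work under two assumptions.

\begin{assumption}\label{as_x}
The elements of $x$ are independent and identically distributed (i.i.d.) according to a fixed prior with mean zero and variance one.
\end{assumption}
\begin{assumption}\label{as_A}
The law of $A^{*}A$ is invariant under unitary conjugation (orthogonal conjugation if $\K=\R$). In the large system limit $N\to\infty$, $M/N\to\delta\in(0,1]$, the empirical eigenvalue distribution of $AA^{*}$ tends almost surely to a deterministic law $\rho$ that is not concentrated at zero. Moreover, $\limsup\|A\|_{\op}$ is almost surely at most a deterministic constant.
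\end{assumption}

The standard algorithm for this model is expectation propagation (EP)~\cite{Cespedes14}, also known as orthogonal or vector approximate message passing (AMP)~\cite{Ma17,Rangan19}. Its state evolution (SE) was proved by Takeuchi~\cite{Takeuchi17} and by Rangan, Schniter, and Fletcher~\cite{Rangan19}. When the SE has one fixed point (FP), the mean-square error (MSE) of EP agrees with the replica prediction~\cite{Takeda06} for the Bayes-optimal MSE. When there are several FPs, EP stops at the worst one, which can be far from optimal. It is widely conjectured that no efficient algorithm does better. See \cite{Krzakala12} and \cite[Conjecture~1.1]{Celentano22} for i.i.d.\ matrices, and \cite{Maillard20} for invariant ones.

The evidence for this conjecture consists of lower bounds for restricted classes of estimators. For Gaussian matrices, such bounds cover first-order methods with a fixed number of iterations~\cite{Celentano20} and convex regularization~\cite{Celentano22}. Tan, Yang, and Rush~\cite{Tan26} extended the latter bound to invariant matrices, for separable penalties. A much richer class is formed by polynomials of growing degree~\cite{Schramm22,Sohn25}. For a rank-one matrix observed in independent Gaussian noise, AMP was proved to be optimal among polynomials of constant degree by Montanari and Wein~\cite{Montanari25}, and of degree $o(N^{1/60})$ by Li~\cite{Li26}. Fu, Jones, Sohn, and Wein~\cite{Fu26} reached degree $o(N)$ under a stability condition. These are the closest earlier results. Their proofs expand in the independent noise entries, which an invariant matrix does not have.

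This paper proves the conjecture for the model~(\ref{system}) and all polynomial estimators of degree $o(N)$. Only the degree in $y$ is restricted. The coefficients may be obtained from $A$ by unlimited computation, so that the bound applies to almost every individual matrix.

\paragraph*{Notation}
We regard $\K^{n}$ as a real Euclidean space. Polynomials, degrees, gradients, and tensors refer to real coordinates. A random vector or matrix is \emph{standard} if its real coordinates are independent $\mathcal{N}(0,1)$ variables. We write $|\cdot|$ for the Euclidean norm, $\|F\|=(\E|F|^{2})^{1/2}$ for the $L^{2}$ norm, and $\langle\cdot,\cdot\rangle$ for the real $L^{2}$ inner product. A star denotes the adjoint. The constant $C$ may change from line to line and never depends on $N$.

An \emph{observation of $u$ with signal-to-noise ratio (SNR) matrix $J$} is $Qu+w$, where $Q^{*}Q=\beta J$ and $w$ is standard and independent of $u$. We denote by $\mmse(r)$ the minimum MSE for one element of $x$ observed with SNR $r$.

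\section{Expectation Propagation}
The model~(\ref{system}) has the SNR matrix $J=A^{*}A/\sigma^{2}$. Let $\mu$ be the limiting eigenvalue distribution of $J$, including the zero eigenvalues, and define
\begin{align}
\phA(\gamma)&=\left(\int\frac{d\mu(s)}{\gamma+s}\right)^{-1}-\gamma,\\
\phB(r)&=\frac{1}{\mmse(r)}-r .
\end{align}
In terms of the inverses of the extrinsic variances, the SE reads
\begin{equation}\label{SE}
\gamma_{0}=1,\quad r_{t}=\phA(\gamma_{t}),\quad\gamma_{t+1}=\phB(r_{t}).
\end{equation}
Let $\eta_{t}$ be the element-wise posterior mean for additive Gaussian noise of variance $1/r_{t}$. Starting from $x^{0}=0$, EP alternates between a linear module and a denoising module:
\begin{align}
h^{t}&=x^{t}+\frac{\gamma_{t}+r_{t}}{r_{t}\sigma^{2}}(\gamma_{t}I+J)^{-1}A^{*}(y-Ax^{t}),\label{modA}\\
x^{t+1}&=\frac{1}{\gamma_{t+1}}\left(\frac{\eta_{t}(h^{t})}{\mmse(r_{t})}-r_{t}h^{t}\right).\label{modB}
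\end{align}
Its estimate in iteration $t$ is $\eta_{t}(h^{t})$. We use the following case of the SE theorem, and only in Section~\ref{sec5}.

\begin{lemma}[\cite{Takeuchi17} for $\mathbb{C}$, \cite{Rangan19} for $\R$]\label{lem_SE}
If the prior is bounded, then $N^{-1}|x-\eta_{t}(h^{t})|^{2}\to\mmse(r_{t})$ almost surely for each $t$.
\end{lemma}

The next fact is also known (cf.~\cite{Ma17}).

\begin{lemma}\label{lem_mono}
The functions $\phA$ and $\phB$ are nondecreasing, and $r_{t}$ increases to an FP $r_{\infty}>0$ of $\phA\circ\phB$.
\end{lemma}
\begin{IEEEproof}
The Cauchy--Schwarz inequality gives $\phA'\geq0$. Correcting the posterior mean linearly with a second observation of SNR $s$ gives $1/\mmse(r+s)\geq1/\mmse(r)+s$, so $\phB$ is nondecreasing. Both maps are continuous, $\phA$ is positive and bounded, and $\gamma_{1}\geq\phB(0)=\gamma_{0}$.
\end{IEEEproof}

We write $\EP(\sigma)=\mmse(r_{\infty})$. Since $\phA$ is strictly decreasing in $\sigma$, the function $\EP$ is nondecreasing. It therefore has at most countably many jumps.

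\section{Main Result}\label{sec3}
For a deterministic matrix $J\succeq0$, let
\begin{equation}
\mse_{D}(J)=\inf_{\deg f\leq D}\frac{1}{N}\E|x-f(y)|^{2},
\end{equation}
where $y$ is an observation of $x$ with SNR matrix $J$ and $f$ ranges over polynomial maps. For $D=1$ this is the error of the best linear estimator.

If $J'\succeq J$, an observation with SNR matrix $J$ can be produced from one with SNR matrix $J'$ by applying a linear map and adding independent Gaussian noise. Averaging an estimator over this noise increases neither its degree nor its error. Hence $\mse_{D}(J)$ depends only on $J$, and
\begin{equation}\label{order}
\mse_{D}(J')\leq\mse_{D}(J)\leq1\quad\text{for }J'\succeq J .
\end{equation}
In the next two theorems $J=A^{*}A/\sigma^{2}$. Thus $\mse_{D}(J)$ is random, and the polynomial is optimized separately for each $A$.

\begin{theorem}\label{thm1}
Suppose that $r>0$ satisfies
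\begin{equation}\label{barrier}
\phA(\phB(r))<r .
\end{equation}
Then there is a constant $c>0$ such that, almost surely,
\begin{equation}\label{main}
\liminf_{N\to\infty}\mse_{cN}(J)\geq\mmse(r).
\end{equation}
In particular, for every $\sigma'\in(0,\sigma)$ there is $c>0$ such that the left-hand side of (\ref{main}) is almost surely at least $\EP(\sigma')$.
\end{theorem}

\begin{theorem}\label{thm2}
Suppose that the prior is bounded.

(a) For every $t$ there is $b$ such that $D=(\log N)^{b}$ satisfies $\limsup_{N}\E\,\mse_{D}(J)\leq\mmse(r_{t})$.

(b) For every $\sigma'>\sigma$ there is $C$ such that, almost surely, $\mse_{CN}(J)$ exceeds by at most $o(1)$ the Bayes-optimal MSE for the same matrix $A$ at noise level $\sigma'$.
\end{theorem}

The last assertion of Theorem~\ref{thm1} holds because the FP $r_{\infty}$ for $\sigma'$ satisfies (\ref{barrier}) for $\sigma$. If $\EP$ is left-continuous at $\sigma$, it follows that
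\begin{equation}
\liminf_{N\to\infty}\mse_{D}(J)\geq\EP(\sigma)\quad\text{for every }D=o(N)
\end{equation}
almost surely. If in addition the prior is bounded and $D\geq N^{a}$ for some $a>0$, then $\mse_{D}(J)\to\EP(\sigma)$ in probability. Theorem~\ref{thm2}(b) shows that the linear scale of the degree cannot be improved. Theorem~\ref{thm2} parallels the upper bounds in \cite{Fu26}.

As an example, suppose that $\delta<r\,\mmse(r)$ for some $r$. This says that $\delta$ is below the belief-propagation threshold for noiseless recovery. Since $\mu(\{0\})\geq1-\delta$, we have $\phA(\gamma)\leq\gamma\delta/(1-\delta)$, and (\ref{barrier}) holds for \emph{every} spectrum and \emph{every} $\sigma>0$. Neither shaping the spectrum nor lowering the noise then takes an estimator of degree $o(N)$ below the floor $\mmse(r)$.

Theorem~\ref{thm1} concerns polynomial estimators and is not a bound for all polynomial-time algorithms. It does not cover $\sigma=0$, or the unbounded spectra allowed in \cite{Takeuchi17}.

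We derive Theorem~\ref{thm1} from a general theorem on \emph{Gaussian systems} with vector-valued signals. Let $u_{1},\ldots,u_{n}$ be independent copies of $u=(u^{0},\ldots,u^{p-1})\in\K^{p}$, and let $G\in\K^{m\times n}$ be standard. Fix $p\times p$ matrices $\sH_{1},\ldots,\sH_{k}$ and $S\succeq0$, and positive numbers $\alpha_{1},\ldots,\alpha_{k}$. Each row $a$ of $G$ has a type $b$ and the gain $H_{a}=\sH_{b}$. There are at most $\alpha_{b}N$ rows of type $b$. The data are $G$, the measurements
\begin{equation}\label{gauss}
y_{a}=\frac{1}{\sqrt N}H_{a}\sum_{j=1}^{n}G_{aj}u_{j}+w_{a},
\end{equation}
and observations $z_{j}$ of $u_{j}$ with SNR matrix $S$. All noises are standard, and the signals, the matrix, and the noises are independent. Let $\Gamma(R)$ be the error covariance of the posterior mean of $u$ given an observation with SNR matrix $R$, and put
\begin{equation}
\mathcal{R}(\Gamma)=\sum_{b=1}^{k}\alpha_{b}\sH_{b}^{*}(I+\sH_{b}\Gamma\sH_{b}^{*})^{-1}\sH_{b}.
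\end{equation}

\begin{theorem}\label{thm3}
Suppose that $\E|u|^{2}<\infty$ and that $R\succ0$ satisfies
\begin{equation}\label{super}
\mathcal{R}(\Gamma(S+R))\prec R .
\end{equation}
For every $\eps>0$ there are $c>0$ and $N_{0}$ such that the following holds for $n=N\geq N_{0}$. If $f_{1},\ldots,f_{N}$ are polynomials of degree at most $cN$ in $(y,z)$, with coefficients that are arbitrary measurable functions of $G$, then
\begin{equation}
\frac1N\sum_{j}\|u_{j}^{0}-f_{j}\|^{2}\geq\Gamma(S+R)_{00}-\eps .
\end{equation}
\end{theorem}

Theorem~\ref{thm3} is proved in Section~\ref{sec4}. To deduce Theorem~\ref{thm1}, we build a Gaussian system from which Gram--Schmidt orthogonalization produces the invariant model. Orthogonalization was used for a reduction between two other models in \cite{Bresler25}. We also need concentration of a Haar matrix $V$ in $\mathrm{U}(N)$ or $\mathrm{SO}(N)$ \cite[Theorem~5.17]{Meckes19}. If $F$ is $1$-Lipschitz for the Frobenius norm, then
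\begin{equation}\label{conc}
\Pr(|F(V)-\E F(V)|\geq s)\leq2e^{-(N-2)s^{2}/24}.
\end{equation}

\begin{IEEEproof}[Proof of Theorem~\ref{thm1}]
\emph{Step 1: The Gaussian system.}
Put $\gamma=\phB(r)$. Condition~(\ref{barrier}) says that $\int(\gamma+s)^{-1}d\mu(s)>(\gamma+r)^{-1}$. Choose levels $s_{0}<s_{k}<\cdots<s_{1}$ that are not atoms of $\mu$, with $s_{1}$ above the bound on $\limsup\|J\|_{\op}$. They define the intervals $I_{0}=[0,s_{0}]$, $I_{k}=(s_{0},s_{k}]$, \ldots, $I_{1}=(s_{2},s_{1}]$. For $\eps>0$ define
\begin{gather*}
\alpha_{b}=\mu(I_{b})+\eps,\quad\alpha_{b}'=(1+\eps)\alpha_{b}\quad(b\geq1),\\
\alpha_{0}'=1-\textstyle\sum_{b\geq1}\alpha_{b}',\quad\nu_{b}=(\gamma+s_{b}+3\eps)^{-1}\quad(b\geq0).
\end{gather*}
Take $s_{0}$ slightly above the bottom of the support of $\mu$, the grid fine, and then $\eps$ small. This gives $\alpha_{0}'>0$ and
\begin{equation}\label{quant}
\sum_{b=0}^{k}\alpha_{b}'\nu_{b}>\frac{1}{\gamma+r}.
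\end{equation}
Let $m_{b}$ be the number of eigenvalues of $J$ in $I_{b}$. Call the spectrum \emph{typical} if $\|J\|_{\op}\leq s_{1}$ and $m_{b}\leq\alpha_{b}N$ for $b\geq1$. Almost surely it is typical for all large $N$. We condition on a typical spectrum, and all estimates below are uniform in it.

Put $\tau_{b}=1/(s_{b}-s_{0})$, so that $\tau_{1}<\cdots<\tau_{k}$. Let $u^{0}$ follow the prior, and let $v^{b}=u^{0}+\omega^{b}$. Here $\omega^{b}$ is the value at time $\tau_{b}$ of an independent Brownian motion in $\K$, normalized by $\E|\omega^{b}|^{2}=\tau_{b}$. Choose an upper triangular matrix $Q$ with
\[
Q\big(\nu_{0}+\min(\tau_{b},\tau_{b'})\big)_{b,b'=1}^{k}Q^{*}=I,
\]
and set $(u^{1},\ldots,u^{k})=Qv$ and $p=k+1$. For each $b\geq1$, the vectors $(u^{b},\ldots,u^{k})$ and $(v^{b},\ldots,v^{k})$ determine each other linearly.

We use $m_{b}$ rows of type $b$, with gain $\sH_{b}=\chi\Pi_{b}$. Here $\Pi_{b}$ projects onto the coordinates $b,\ldots,k$, and $\chi$ is a large constant. With $e_{i}=1-\sum_{b=1}^{i}\alpha_{b}'$, define
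\begin{align*}
S&=\diag(s_{0}+2\eps,0,\ldots,0),\\
R&=\diag(\eps,e_{1}^{-1}-1,\ldots,e_{k}^{-1}-1).
\end{align*}

\emph{Step 2: Verification of (\ref{super}).}
Consider an observation of $u$ with SNR matrix $S+R$. Given $u^{0}$, this observation and $u$ are jointly Gaussian, with a mean linear in $u^{0}$ and a fixed covariance. For estimating $u^{0}$, it is therefore equivalent to a scalar observation with some SNR $r'$, and
\begin{equation}\label{rankone}
\Gamma(S+R)=\Gamma'+\mmse(r')\,qq^{*}.
\end{equation}
The number $r'$, the matrix $\Gamma'$, and the vector $q$ do not depend on the prior.

We evaluate (\ref{rankone}) for a Gaussian prior of variance $1/\gamma$, which replaces $\mmse(r')$ by $1/(\gamma+r')$. After coordinate $0$ is observed, $u^{0}$ has variance $\nu_{0}$, and $u^{1},\ldots,u^{k}$ are independent with unit variance. Their final error covariance is thus $\diag(e_{1},\ldots,e_{k})$. Knowing $u^{b},\ldots,u^{k}$ exactly would reduce the variance of $u^{0}$ to $(\nu_{0}^{-1}+\tau_{b}^{-1})^{-1}=\nu_{b}$, since $v^{b}$ is sufficient. With $\nu_{k+1}=\nu_{0}$, the squared regression coefficient of $u^{0}$ on $u^{i}$ is therefore $\nu_{i+1}-\nu_{i}$. Hence
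\[
\frac{1}{\gamma+r'}=\nu_{1}+\sum_{i=1}^{k}e_{i}(\nu_{i+1}-\nu_{i})=\sum_{b=0}^{k}\alpha_{b}'\nu_{b},
\]
and (\ref{quant}) gives $r'<r$.

We return to the true prior. Lemma~\ref{lem_mono} gives $\phB(r')\leq\gamma$, so
\begin{equation}\label{gap}
\Gamma(S+R)_{00}=\mmse(r')\geq\frac{1}{\gamma+r'}>\mmse(r).
\end{equation}
By (\ref{rankone}), the block of $\Gamma(S+R)$ on the coordinates $1,\ldots,k$ dominates $\diag(e_{1},\ldots,e_{k})$. For every $\chi$ we obtain
\[
\mathcal{R}(\Gamma(S+R))\preceq\frac{\diag(0,e_{1}^{-1}-1,\ldots,e_{k}^{-1}-1)}{1+\eps}\prec R .
\]

\emph{Step 3: Simulation.}
Now let $x=u^{0}$, $v^{b}$, and $\omega^{b}$ denote the vectors in $\K^{N}$ formed from the $N$ independent copies. Order the rows of $G$ by type and orthonormalize them. Let $V_{b}^{*}$ consist of the resulting rows of type $b$, and let $V_{0}^{*}$ complete the basis. The projections $V_{b}V_{b}^{*}$ have the same joint law as the spectral projections of $J$ for the intervals $I_{b}$, and we identify them.

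Since $m\leq(1-\alpha_{0}')N$, the smallest singular value of $G$ is at least $\sqrt N/C$ with probability $1-o(1)$~\cite{Bai10}. On this event $V_{b}^{*}=L_{b}G_{\leq b}/\sqrt N$ with $\|L_{b}\|_{\op}\leq C$, where $G_{\leq b}$ consists of the rows of type at most $b$. Each of these rows measures $u^{b},\ldots,u^{k}$, and hence $v^{b}$. Linear functions of $y$ therefore provide
\[
V_{b}^{*}x+V_{b}^{*}\omega^{b},\qquad b=1,\ldots,k,
\]
up to an independent Gaussian error whose joint covariance is at most $C\chi^{-2}I$. The vectors $V_{b}^{*}\omega^{b}$ are independent with covariances $\tau_{b}I$, because $V_{b}^{*}V_{b'}=0$ for $b\neq b'$. For $\chi$ large, these functions and $z$ form an observation of $x$ whose SNR matrix dominates
\[
(s_{0}+2\eps)I+\sum_{b\geq1}(\tau_{b}^{-1}-\eps)V_{b}V_{b}^{*}\succeq J+\eps I .
\]
Apply Theorem~\ref{thm3} to the best polynomial in this observation, using the zero estimator outside the event above. By (\ref{order}) and (\ref{gap}), there are $c,\eps'>0$ such that, for large $N$,
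\begin{equation}\label{mean}
\E\,\mse_{cN}(J+\eps I)\geq\mmse(r)+\eps' .
\end{equation}

\emph{Step 4: Almost every matrix.}
Write $J=V\Lambda V^{*}$, with $V$ Haar in $\mathrm{U}(N)$ or $\mathrm{SO}(N)$. Let $\mathcal{V}$ be the set of $V$ with $\mse_{cN}(V\Lambda V^{*})<\mmse(r)$, and suppose that $\Pr(\mathcal{V})\geq N^{-2}$. By (\ref{conc}), the distance from $V$ to $\mathcal{V}$ is less than $\eps/(2s_{1})$ with probability $1-o(1)$. In that case $J+\eps I\succeq V'\Lambda V'^{*}$ for some $V'\in\mathcal{V}$, so that $\mse_{cN}(J+\eps I)<\mmse(r)$. This contradicts (\ref{mean}) for large $N$. Hence $\Pr(\mathcal{V})<N^{-2}$, and the Borel--Cantelli lemma gives (\ref{main}).
\end{IEEEproof}

\section{Proof of Theorem~\ref{thm3}}\label{sec4}
\subsection{Technical Lemmas}
We first treat estimators of low joint degree in $(G,y,z)$. The proof is a cavity argument~\cite{Talagrand11} arranged as an induction on the degree. An error bound at degree $d-1$ limits the information that a polynomial of degree $d$ can extract from each row. This in turn bounds the error for each column at degree $d$. The difficulty is that a bound on the plain MSE is too weak to be iterated, so we prove a bound with a random weight. The restriction on $G$ is removed in Section~\ref{sec4c}.

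For functions of a standard vector we use the Hermite expansion
\begin{equation}\label{parseval}
\langle F,F'\rangle=\sum_{l\geq0}\frac{1}{l!}\langle\E\nabla^{l}F,\E\nabla^{l}F'\rangle .
\end{equation}

\begin{lemma}\label{lem_herm}
Let $P,P_{1},\ldots,P_{n}$ be polynomials of degree at most $D$ in a standard vector of $\R^{n}$. Then
\begin{equation}\label{bern}
\begin{split}
\textstyle\sum_{i}\|\partial_{i}P\|^{2}&\leq D\|P\|^{2},\\
\textstyle\|\sum_{i}\partial_{i}P_{i}\|^{2}&\leq(n+D)\textstyle\sum_{i}\|P_{i}\|^{2}.
\end{split}
\end{equation}
Suppose further that $D\leq N$, $n=O(N)$, and $\lambda\geq1$. If $\|T\|_{\op}\leq\lambda$, $\|Q\|_{\op}\leq\lambda^{2}$, $|v|\leq\lambda\sqrt N$, and $\xi$ is standard, then
\begin{equation}\label{affine}
\|(e^{\tr(Q\nabla^{2})}P)(T\xi+v)\|\leq e^{C\lambda^{2}\sqrt{DN}}\|P\| .
\end{equation}
\end{lemma}
\begin{IEEEproof}
The first bound follows from (\ref{parseval}). The second follows by duality from $\|\partial_{i}^{*}P\|^{2}=\|P\|^{2}+\|\partial_{i}P\|^{2}$. Thus, on polynomials of degree at most $D$, the operators $v\cdot\nabla$ and $\tr(Q\nabla^{2})$ have norms at most $|v|\sqrt D$ and $\|Q\|_{\op}\sqrt{D(n+D)}$. Put $Q'=Q+(TT^{*}-I)/2$ and $P'=e^{v\cdot\nabla+\tr(Q'\nabla^{2})}P$. Then $\|P'\|\leq e^{C\lambda^{2}\sqrt{DN}}\|P\|$. The $l$th Hermite coefficient of the function in (\ref{affine}) is $(T^{*})^{\otimes l}\E\nabla^{l}P'$, so the norm of that function is at most $\lambda^{D}\|P'\|$.
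\end{IEEEproof}

Until Section~\ref{sec4c}, we assume that $|u|\leq B$ and write $\Gamma=\Gamma(S+R)$. We fix a Hermitian matrix $\Gamma_{0}$ with
\begin{equation}\label{G0}
\Gamma_{0}\prec\Gamma,\quad I+\sH_{b}\Gamma_{0}\sH_{b}^{*}\succ0,\quad\mathcal{R}(\Gamma_{0})\prec R .
\end{equation}
We allow systems with $n\leq N$ columns and with additional \emph{auxiliary} rows, each of which has a gain $2\sH_{b}$. The other rows are called regular. The \emph{defect} of a system is $N-n$ plus the number of auxiliary rows. Column $j$ means the triple $(u_{j},z_{j},(G_{aj})_{a})$. A \emph{data polynomial} is a polynomial in $(G,y,z)$, and degree $-1$ means the zero polynomial.

Let $\kappa\in(0,1)$ be a small constant. A random vector $\Psi\in\K^{p}$ is a \emph{weight} if it is a sum of square-integrable functions, each depending on $w$ and on at most $\kappa N$ columns. A system has property $\mathsf{P}(d)$ if
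\begin{equation}\label{Pd}
\frac1N\sum_{j=1}^{n}\|u_{j}^{*}\Psi-f_{j}\|^{2}\geq\E[\Psi^{*}\Gamma_{0}\Psi]
\end{equation}
for all weights $\Psi$ and all $\K$-valued data polynomials $f_{j}$ of degree at most $d$.

Write $g_{a}=(G_{aj})_{j}$, and let $\E_{a}$ be the expectation over $(g_{a},w_{a})$. Put $W_{a}=I+H_{a}\Gamma_{0}H_{a}^{*}$ for a regular row and $W_{a}=I$ for an auxiliary row. For a real function $F$ define
\[
\mathcal{T}_{a}F=W_{a}^{1/2}\E_{a}[w_{a}F]=W_{a}^{1/2}\E_{a}\nabla_{w_{a}}F .
\]
On vectors, $\mathcal{T}_{a}$ acts on each real component.

\begin{lemma}\label{lem_row}
For every $\ell$ and $\eps>0$ there is an integer $L$, independent of $N$, $d$, and $\kappa$, with the following property. Consider a system and $0\leq d\leq\kappa N$. Suppose that $\mathsf{P}(d-1)$ holds for all systems whose defect is larger by at most $L$. Then
\begin{equation}\label{row}
\|\mathcal{T}_{a_{l}}\cdots\mathcal{T}_{a_{1}}f\|\leq(1+\eps)\|f\|
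\end{equation}
for all $l\leq\ell$, all distinct rows $a_{1},\ldots,a_{l}$, and all real data polynomials $f$ of degree at most $d$.
\end{lemma}
\begin{IEEEproof}
The operators commute, and those of auxiliary rows are contractions by Bessel's inequality. We may thus assume that all the rows are regular, and that $\|f\|=1$. Fix $i\leq l$ and put $a=a_{i}$. A real component of $\mathcal{T}_{a_{i-1}}\cdots\mathcal{T}_{a_{1}}f$ has the form $F=\E_{a_{1}}\cdots\E_{a_{i-1}}[\phi f]$, where $\phi$ is multilinear in $w_{a_{1}},\ldots,w_{a_{i-1}}$ with bounded coefficients. There are at most $(\beta p)^{\ell}$ components. It suffices to prove $\|\mathcal{T}_{a}F\|^{2}\leq\|F\|^{2}+C\eps'$ for an arbitrarily small $\eps'$.

Write $y_{a}=Z_{a}g_{a}+w_{a}$, where $Z_{a}=N^{-1/2}H_{a}(u_{1},\ldots,u_{n})$ satisfies $\|Z_{a}\|_{\op}\leq C$. Define
\[
U=\E_{a}[w_{a}F],\quad X=\E_{a_{1}}\cdots\E_{a_{i}}[\phi(\nabla_{y})\nabla_{g_{a}}f],
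\]
where $\nabla_{g_{a}}$ is taken at fixed $y$. Integration by parts gives $\E_{a}[g_{a}F]=X+Z_{a}^{*}U$. By Bessel's inequality,
\begin{equation}\label{bessel}
\|U\|^{2}+\|X+Z_{a}^{*}U\|^{2}\leq\|F\|^{2}\leq C .
\end{equation}
We shall delete the rows $a_{1},\ldots,a_{i}$, add at most $L$ auxiliary rows, and construct a vector $\hat X$ of data polynomials of the new system, of degree at most $d-1$, with $\|\hat X-X\|\leq\eps'$. This is enough. Indeed, each data variable is a sum of terms that involve at most one column, so $H_{a}^{*}U$ is a weight. Property $\mathsf{P}(d-1)$ then gives
\[
\|\hat X+Z_{a}^{*}U\|^{2}\geq\E[U^{*}H_{a}\Gamma_{0}H_{a}^{*}U],
\]
and (\ref{bessel}) yields $\|\mathcal{T}_{a}F\|^{2}=\E[U^{*}W_{a}U]\leq\|F\|^{2}+C\eps'$.

For each deleted row, with matrix $Z$, take an auxiliary row $(g^{+},y^{+})$ with $y^{+}=2Zg^{+}+w^{+}$. Using fresh standard vectors $g',w'$ and small $\theta,\vartheta>0$, form the simulated row
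\begin{align*}
g&=\sqrt{1-\vartheta}\,g^{+}+\sqrt{\vartheta}\,g',\\
y&=\frac{y^{+}}{2\sqrt{1-\vartheta}}+\sqrt{3/4-\theta}\,w'.
\end{align*}
Given the signals, $g$ is standard. The residual $y-Zg$ is Gaussian and independent of $g$, and in real coordinates its covariance is
\[
\Omega=(1-\theta)I+\frac{\vartheta}{1-\vartheta}\Big(ZZ^{*}+\frac I4\Big).
\]
Given $\theta$, choose $\vartheta$ so that $(1-\theta)I\preceq\Omega\preceq I$. The density $\Lambda$ of the simulated rows relative to the true ones is then a bounded function of the residuals. It tends to one as $\theta\to0$, locally uniformly in the residuals and uniformly in the signals.

Let $X'$ be the average of $\phi(\nabla_{y})\nabla_{g_{a}}f$, evaluated at the simulated rows, over all the vectors $g',w'$. Its entries are data polynomials of degree at most $d-1$. Integration by parts in $(g',w')$, Bessel's inequality, and $\Lambda\leq C$ give $\|X'\|^{2}\leq C/\vartheta$. The mean of $X'$ over the new auxiliary rows is
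\[
\bar X=\E_{a_{1}}\cdots\E_{a_{i}}\big[\Lambda\,\phi(\Omega^{-1}w)(g_{a}-Z_{a}^{*}\Omega^{-1}w_{a})f\big],
\]
where each row uses its own $\Omega$. The same formula with $\Omega=I$ and $\Lambda=1$ gives $X$. As $\theta\to0$, the factors $\Lambda\phi(\Omega^{-1}w)$ and $\Lambda\phi(\Omega^{-1}w)\Omega^{-1}w_{a}$ converge in $L^{2}$ to $\phi(w)$ and $\phi(w)w_{a}$, uniformly in the signals. Bessel's inequality for the term with $g_{a}$ and the Cauchy--Schwarz inequality for the other term give $\|\bar X-X\|\leq\eps'/2$ for $\theta$ small.

Finally, let $\hat X$ be the average of $L'$ copies of $X'$ built from independent auxiliary rows. Then $\|\hat X-\bar X\|^{2}\leq C/(\vartheta L')$. Take $L'$ large and $L=\ell L'$.
\end{IEEEproof}

Next fix a column $j$, and let $g=(G_{aj})_{a}$. Removing this column, with $w$ unchanged, gives the \emph{cavity system}. A data polynomial $f$ is a polynomial in $g$, $z_{j}$, $\zeta=(\beta R)^{1/2}u_{j}$, and the cavity data. In these variables define
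\[
P=\E_{g}f,\quad P_{l}=\nabla_{\zeta}^{l}P,\quad F_{l}=\E_{g}\nabla_{g}^{l}f .
\]
By (\ref{G0}), we may take $\kappa$ so small that
\begin{equation}\label{fisher}
\frac1N\sum_{a}H_{a}^{*}W_{a}^{-1}H_{a}\preceq R
\end{equation}
in every system of defect at most $\kappa N$.

\begin{lemma}\label{lem_col}
Let the defect and the degree $d$ of $f$ be at most $\kappa N$. Then
\begin{equation}\label{crude}
\|P_{l}\|\leq C^{l}\sqrt{l!}\,\|f\|\quad\text{for all }l\geq1 .
\end{equation}
If the conclusion of Lemma~\ref{lem_row} holds in the cavity system, then
\begin{equation}\label{sharp}
\|P_{l}\|\leq(1+\eps)\|F_{l}\|+C_{\ell}\sqrt{\kappa}\,\|f\|\quad\text{for }1\leq l\leq\ell .
\end{equation}
The constants do not depend on $\kappa$ or $d$.
\end{lemma}
\begin{IEEEproof}
It suffices to treat real $f$ and fixed $(u_{j},z_{j})$. Given all the signals and $z$, the function $f$ has degree at most $d$ in $(G,w)$. Index the real coordinates of $g$ by $\nu=(a,\iota)$, where $\iota=1$, or $\iota\in\{1,\sqrt{-1}\}$ in the complex case. The signal $u_{j}$ enters $f$ only through the sums $w_{a}+G_{aj}H_{a}u_{j}/\sqrt N$. Differentiation in $\zeta$ along a unit vector $e$ therefore acts as
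\[
\mathcal{D}=N^{-1/2}\textstyle\sum_{\nu}g_{\nu}\partial_{\nu},
\]
where $\partial_{\nu}$ differentiates in $w_{a}$ along $\iota H_{a}(\beta R)^{-1/2}e$.

Multiplication by $g_{\nu}$ equals $d_{\nu}+d_{\nu}^{*}$, with $d_{\nu}=\partial/\partial g_{\nu}$. Split $\mathcal{D}=\mathcal{D}_{-}+\mathcal{D}_{+}$ accordingly. If $F$ has Hermite order $i$ in $g$ and degree at most $d$ in $w$, then (\ref{bern}) gives
\begin{align*}
\|\mathcal{D}_{-}F\|^{2}&\leq C\textstyle\sum_{\nu}\|d_{\nu}F\|^{2}=Ci\|F\|^{2},\\
\|\mathcal{D}_{+}F\|^{2}&\leq\tfrac{i+1}{N}\textstyle\sum_{\nu}\|\partial_{\nu}F\|^{2}\leq C(i+1)\kappa\|F\|^{2}.
\end{align*}
Each of the $(\beta p)^{l}$ components of $P_{l}$ is a sum of $2^{l}$ products of the operators $\mathcal{D}_{\pm}$, applied to $f$ and followed by $\E_{g}$. Only Hermite orders up to $l$ contribute. Each product thus has norm at most $(Cl)^{l/2}$, with an extra factor $\sqrt\kappa$ if it contains $\mathcal{D}_{+}$. This proves (\ref{crude}).

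For (\ref{sharp}), only the product without $\mathcal{D}_{+}$ remains. It gives
\begin{equation}\label{word}
N^{-l/2}\sum_{\nu_{1},\ldots,\nu_{l}}\partial_{\nu_{1}}\cdots\partial_{\nu_{l}}f_{\nu_{1}\ldots\nu_{l}},
\end{equation}
where the $f_{\nu_{1}\ldots\nu_{l}}$ are the entries of $F_{l}$. They are data polynomials of the cavity system of degree at most $d$. If $\Phi$ has degree at most $d$ in $(G,w)$, its Hermite expansion gives
\begin{multline*}
\sum_{\nu}\|\partial_{\nu}^{*}(1-\E_{a})\Phi\|^{2}\\
\leq C\sum_{a}\big(\|(1-\E_{a})\Phi\|^{2}+\|\nabla_{w_{a}}\Phi\|^{2}\big)\leq Cd\|\Phi\|^{2}.
\end{multline*}
By duality, the map $(\Phi_{\nu})\mapsto N^{-1/2}\sum_{\nu}(1-\E_{a})\partial_{\nu}\Phi_{\nu}$ has norm at most $C\sqrt\kappa$ on such functions. Without the factor $1-\E_{a}$ its norm is at most $C$, by (\ref{bern}). We may therefore replace each $\partial_{\nu}$ in (\ref{word}) by $\E_{a}\partial_{\nu}$, one at a time, at a total cost of $C_{\ell}\sqrt\kappa\|f\|$.

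Terms with a repeated row now vanish. Collecting all components, we obtain the tensor
\[
\sum_{a_{1},\ldots,a_{l}\text{ distinct}}(K_{\nu_{1}}\otimes\cdots\otimes K_{\nu_{l}})\,\mathcal{T}_{a_{1}}\cdots\mathcal{T}_{a_{l}}f_{\nu_{1}\ldots\nu_{l}},
\]
where the sum is over $\nu_{1},\ldots,\nu_{l}$ and $K_{\nu}=\bar\iota\,(\beta NR)^{-1/2}H_{a}^{*}W_{a}^{-1/2}$. By (\ref{fisher}), $\sum_{\nu}K_{\nu}K_{\nu}^{*}\preceq I$. The block row $(K_{\nu})_{\nu}$ and its tensor powers are thus contractions, and (\ref{row}) bounds the norm of the tensor by $(1+\eps)\|F_{l}\|$.
\end{IEEEproof}

The last lemma is a single-letter version of the dual certificates of \cite{Sohn25,Fu26}. Let $(u,z)$ have the law of $(u_{j},z_{j})$. Put $Y=(\beta R)^{1/2}u+\xi$, with $\xi$ standard and independent, and $\hat u=\E[u|Y,z]$. The covariance of $u-\hat u$ is $\Gamma$.

\begin{lemma}\label{lem_dual}
For every $\eps>0$ there is a function $\psi(u,z,\xi)\in\K^{p}$, with finite moments, such that $\E[\psi|Y,z]=0$, $\|\psi-(u-\hat u)\|\leq\eps$, and $\psi_{l}=\E_{\xi}\nabla_{\xi}^{l}\psi$ satisfies $\|\psi_{l}\|\leq C_{\eps}^{l+1}$ for all $l$.
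\end{lemma}
\begin{IEEEproof}
Let $\Lambda$ be the density of $(Y,z)$ relative to the standard Gaussian law. Since $u$ is bounded, $\Lambda$ and $\Lambda\hat u$ are integrals, against finite measures, of exponentials of linear forms with bounded coefficients. The law of $(Y,z)$ weighted by $\Lambda^{2}$ has all exponential moments. Polynomials are therefore dense in its $L^{2}$ space, which contains $1/\Lambda$. Choose a polynomial $q(Y,z)$ with $\|q\Lambda-1\|\leq\eps/(2B)$, and put $\psi=q\Lambda(u-\hat u)$. The first two properties are immediate. The third follows by differentiating under the integrals.
\end{IEEEproof}

\subsection{Proof by Induction}
\begin{proposition}\label{prop}
Under (\ref{G0}) and $|u|\leq B$, there are $\kappa>0$ and $L$ such that $\mathsf{P}(d)$ holds, for $d\geq-1$, in every system of defect at most $\kappa N-(L+1)(d+1)$.
\end{proposition}
\begin{IEEEproof}
The constants are chosen in the following order. We take $\eps$ small in terms of $B$ and $\Gamma-\Gamma_{0}$, and then $\psi$ from Lemma~\ref{lem_dual}. With $C$ from (\ref{crude}), we take $\ell$ such that $\sum_{l>\ell}C_{\eps}^{l+1}C^{l}/\sqrt{l!}\leq\eps$. We then take $L$ from Lemma~\ref{lem_row}, and finally $\kappa$ small.

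Consider a system as in the statement, and assume the proposition for $d-1$. Lemma~\ref{lem_row} applies to each cavity system, so (\ref{crude}) and (\ref{sharp}) hold for each column. For $d=-1$ they are trivial, so the argument below also starts the induction.

Fix $j$ and $f=f_{j}$, and drop the index $j$ from $u_{j}$ and $z_{j}$. Suppose first that $\Psi$ is a function of the cavity variables with $\|\Psi\|\leq1$. Put $e=\|u^{*}\Psi-f\|$ and $v^{2}=\E[\Psi^{*}\Gamma\Psi]\leq B^{2}$. By (\ref{parseval}),
\begin{gather}
e^{2}=\|u^{*}\Psi-P\|^{2}+\sum_{l\geq1}\|F_{l}\|^{2}/l!,\label{e2}\\
\sum_{l\geq0}\|\psi_{l}^{*}\Psi\|^{2}/l!=\|\psi^{*}\Psi\|^{2}\leq(v+\eps)^{2}.\label{psi2}
\end{gather}
Let $\tilde P$ be the polynomial with $\E_{\xi}\tilde P(\zeta+\xi)=P(\zeta)$ for all $\zeta$. Its coefficients depend only on $z$ and the cavity variables. The latter are independent of $(u,z,\xi)$, so $\langle\psi^{*}\Psi,\tilde P(Y)\rangle=0$. Expanding in $\xi$ gives
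\begin{equation}\label{pair}
\langle\psi^{*}\Psi,u^{*}\Psi\rangle=\langle\psi_{0}^{*}\Psi,u^{*}\Psi-P\rangle-\sum_{l\geq1}\frac{\langle\psi_{l}^{*}\Psi,P_{l}\rangle}{l!}.
\end{equation}
The left-hand side is at least $v^{2}-\eps B$. By (\ref{crude}), the terms with $l>\ell$ contribute at most $\eps\|f\|$. For $\kappa$ small, (\ref{sharp}), (\ref{e2}), (\ref{psi2}), and the Cauchy--Schwarz inequality bound the other terms by $(v+\eps)\{(1+\eps)e+\eps\|f\|\}$. Since $\|f\|\leq e+B$, we obtain $v^{2}\leq ve+C_{B}\eps(1+e)$, where $C_{B}$ denotes constants that depend only on $B$. If $e<v$, then $v^{2}-e^{2}\leq2v(v-e)$. In all cases, therefore,
\begin{equation}\label{single}
e^{2}\geq v^{2}-C_{B}\eps .
\end{equation}

Now let $\Psi$ be any weight. By homogeneity we may assume that $\|\Psi\|=1$. Let $\Psi_{j}$ be its average over column $j$, and put $\eps_{j}=\|\Psi-\Psi_{j}\|$. The Efron--Stein decomposition over the independent columns gives $\sum_{j}\eps_{j}^{2}\leq\kappa N$. Applying (\ref{single}) to $\Psi_{j}$ and using the triangle inequality, we find
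\[
\|u_{j}^{*}\Psi-f_{j}\|^{2}\geq\E[\Psi^{*}\Gamma\Psi]-C_{B}(\eps+\eps_{j}).
\]
Since $n\geq(1-\kappa)N$, the left-hand side of (\ref{Pd}) is at least $\E[\Psi^{*}\Gamma\Psi]-C_{B}(\eps+\sqrt\kappa)$. As $\Gamma\succ\Gamma_{0}$, this proves $\mathsf{P}(d)$ for $\eps$ and $\kappa$ small.
\end{IEEEproof}

\subsection{Arbitrary Dependence on the Matrix}\label{sec4c}
We finish with a random self-reduction. Weak side information allows us to turn measurements taken with $G$ into measurements taken with any nearby matrix. Averaging an estimator over nearby matrices makes it almost a low-degree polynomial in $G$.

\begin{IEEEproof}[Proof of Theorem~\ref{thm3}]
Put $\Gamma_{0}=\Gamma(S+R)-\eps I$. For $\eps$ small, (\ref{G0}) holds for the \emph{improved} parameters
\[
(1+\eps)\alpha_{b},\quad(1-\eps)^{-1/2}\sH_{b},\quad S+\eps I,\quad R-\eps I .
\]

\emph{Step 1: Bounded signals.}
Let $\Gamma_{B}$ be the analogue of $\Gamma(S+R)$ for $u$ conditioned on $|u|\leq B$. Using the corresponding posterior mean as an estimator of the unconditioned $u$ shows that
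\[
\Gamma(S+R)\preceq\Gamma_{B}+4\E[|u|^{2};|u|>B]\,I .
\]
Fix $B$ with $\Gamma_{B}\succ\Gamma_{0}$ and $\Pr(|u|>B)<\eps/2$. Condition on the set of columns with $|u_{j}|>B$ and on their values, and subtract their contribution from $y$. With probability $1-o(1)$, the number $n$ of remaining columns satisfies $N\leq(1+\eps)n$. Replacing $N$ by $n$ in (\ref{gauss}) only increases the SNR.

Since $\eps$ is arbitrary, it suffices to prove the lower bound $(\Gamma_{0})_{00}-o(1)$ when $|u|\leq B$, $n=N$, there are at most $(1+\eps)\alpha_{b}N$ rows of type $b$, and Proposition~\ref{prop} holds for the improved parameters.

\emph{Step 2: Changing the matrix.}
Let $D=cN$, and let $f_{G}$ be the optimal vector of polynomials of degree at most $D$ for the matrix $G$. It is an orthogonal projection of the signal, so its conditional $L^{2}$ norm is at most $B\sqrt N$. Choose $C_{0}$ with $\Pr(\|G\|_{\op}>C_{0}\sqrt N)\leq e^{-N}$, and reset $f_{G}=0$ on this event. This changes the error by $o(1)$.

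Write (\ref{gauss}) as $y=\mathcal{H}_{G}u+w$, where $u$ now collects all the signals and $\mathcal{H}_{G}$ is linear in $G$. The improved system provides $z$ and
\[
y'=\mathcal{H}_{G}u+\sqrt{1-\eps}\,w,\quad z'=u+(\beta\eps)^{-1/2}w'.
\]
For a matrix $\Delta$ and a polynomial $P(y,z)$, define
\begin{gather*}
\Omega_{\Delta}=\eps I-(\beta\eps)^{-1}\mathcal{H}_{\Delta}\mathcal{H}_{\Delta}^{*},\\
\mathcal{S}_{\Delta}P=\big(e^{\tr(\Omega_{\Delta}\nabla_{y}^{2})/2}P\big)(y'+\mathcal{H}_{\Delta}z',z).
\end{gather*}
If $P$ has degree at most $D$, then $\mathcal{S}_{\Delta}P$ has degree at most $D$ in $(y',z,z')$ and at most $D$ in $\Delta$. If $\Omega_{\Delta}\succeq0$, the exponential averages over Gaussian noise of covariance $\Omega_{\Delta}$. Given $(u,z)$, adding this noise to $y'+\mathcal{H}_{\Delta}z'$ produces exactly the law of $\mathcal{H}_{G+\Delta}u+w$.

Let $G'=\sqrt{1-\theta}\,G+\sqrt\theta\,\tilde G$, with $\tilde G$ standard and independent, and put $\Delta=G'-G$. Fix $\theta>0$ so small that $\Omega_{\Delta}\succeq0$ outside an event $\mathcal{B}$ of probability at most $e^{-N}$. Define the estimator
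\[
\tilde f=\E_{\tilde G}X,\quad X=\mathcal{S}_{\Delta}f_{G'} .
\]

Let $\|P\|_{0}$ be the $L^{2}$ norm of a polynomial when the observations are replaced by a standard vector. Put $\lambda(G)=\exp\{C(1+\|G\|_{\op}^{2}/N)\sqrt c\,N\}$. For large $N$, three applications of (\ref{affine}) give
\begin{equation}\label{three}
\begin{gathered}
\|f_{G'}\|_{0}\leq e^{C\sqrt cN},\quad\|\mathcal{S}_{\Delta}P\|_{0}\leq\lambda(\Delta)\|P\|_{0},\\
\E\big[|P(y',z,z')|^{2}\,\big|\,G\big]\leq\lambda(G)^{2}\|P\|_{0}^{2}.
\end{gathered}
\end{equation}
For the first bound, condition on $u$ and undo the shift by the mean of $(y,z)$. The variable $\|G\|_{\op}$ has mean $O(\sqrt N)$ and Gaussian tails. Hence, for $c$ small, the $L^{8}$ norms of $\lambda(G)$ and $\lambda(\Delta)$ are at most $e^{C\sqrt cN}$. The constants $C$ here do not depend on $c$.

By (\ref{three}) and H\"older's inequality, the contribution of $\mathcal{B}$ to $\tilde f$ has squared $L^{2}$ norm at most $e^{-N/2+C\sqrt cN}$. Outside $\mathcal{B}$ the simulation is exact, and $G'$ is standard. By Jensen's inequality, the normalized error of $\tilde f$ in the improved system is thus at most that of $f_{G}$ in the original system, plus $o(1)$.

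\emph{Step 3: Truncation in $G$.}
Regard $\tilde f$ as a function of $G$ with values in the Hilbert space with norm $\|\cdot\|_{0}$. Split its Hermite expansion as $\tilde f_{\leq K}+\tilde f_{>K}$. We can write $G=\sqrt{1-\theta}\,G'+\sqrt\theta\,G''$, with $G''$ standard and independent of $G'$. Then $X$ has degree at most $D$ in $G''$.

For a unit vector of Hermite order $l$ in $G$, the component of order $i$ in $G''$ has squared norm $\binom li\theta^{i}(1-\theta)^{l-i}$. The sum of these numbers over $i\leq D$ is at most $2^{D}(1-\theta/2)^{l}$. Testing $X$ against functions of $G$ with Hermite orders above $K$, and using (\ref{three}), we obtain
\[
\E\|\tilde f_{>K}\|_{0}^{2}\leq2^{D}e^{-\theta K/2}\,\E\|X\|_{0}^{2}\leq e^{-\theta K/2+C\sqrt cN}.
\]
By hypercontractivity, the $L^{4}$ norm of a Gaussian polynomial of degree $K$ is at most $3^{K/2}$ times its $L^{2}$ norm~\cite{Janson97}. Applying this to $\tilde f_{\leq K}$, and (\ref{three}) to $\tilde f$, gives $(\E\|\tilde f_{>K}\|_{0}^{4})^{1/2}\leq3^{K}e^{C\sqrt cN}$. We now use the last bound in (\ref{three}), with H\"older's inequality on the event $\|G\|_{\op}>C_{0}\sqrt N$. In the improved system,
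\[
\|\tilde f_{>K}\|^{2}\leq e^{C\sqrt cN}\big(e^{-\theta K/2}+3^{K}e^{-N/4}\big).
\]
Take $K=\lfloor\kappa N/(8(L+1))\rfloor$, and then $c$ small. The right-hand side tends to zero, and $\tilde f_{\leq K}$ is a vector of data polynomials of degree at most $K+D$. Proposition~\ref{prop}, with the constant weight $\Psi=(1,0,\ldots,0)$, shows that its normalized error is at least $(\Gamma_{0})_{00}$. The error of $f_{G}$ is therefore at least $(\Gamma_{0})_{00}-o(1)$.
\end{IEEEproof}

\section{Proof of Theorem~\ref{thm2}}\label{sec5}
By Assumption~\ref{as_A} and (\ref{order}), we may suppose that $\|A\|_{\op}\leq C$.

\begin{IEEEproof}[Part (a)]
Since the prior is bounded, each $\eta_{s}$ extends to a bounded holomorphic function on a complex strip around $\R^{\beta}$. In particular, it is Lipschitz. Write $J=V\Lambda V^{*}$ as before. In distribution, (\ref{modA}) is
\[
h^{s}=x^{s}+VD_{s}V^{*}(x-x^{s})+VD_{s}'w,
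\]
where $D_{s},D_{s}'$ are bounded diagonal matrices and $w\in\K^{N}$ is standard.

Condition on $\Lambda$, $x$, and $w$, with $|w|\leq2\sqrt{\beta N}$. Then $|h^{s}|\leq C\sqrt N$, and $h^{s}$ is $C\sqrt N$-Lipschitz in $V$ and $C$-Lipschitz in $x$. Applying a $3$-cycle to the elements of $x$ and the rows of $V$ permutes $h^{s}$, preserves the law of $V$, and moves $x$ by $O(1)$. The conditional means of the elements of $h^{s}$ thus differ from each other by $O(1)$, and so they are bounded. By (\ref{conc}),
\begin{equation}\label{tail}
\Pr\big(\max_{j}|h_{j}^{s}|>B\big)\leq CNe^{-B^{2}/C}\quad\text{for }B\leq\sqrt N .
\end{equation}

For $s=t,\ldots,0$ define $b_{s}=4+\sum_{s<s'\leq t}(b_{s'}+2)$ and $B_{s}=(\log N)^{b_{s}}$. Truncating the Chebyshev series of $\eta_{s}$ on $[-B_{s},B_{s}]^{\beta}$ gives a polynomial of degree at most $k_{s}=B_{s}\log^{2}N$. For large $N$, it is within $1/N$ of $\eta_{s}$ on this box, and it is bounded by $(C+C|h|)^{k_{s}}$ everywhere. Run (\ref{modA}) and (\ref{modB}) with these polynomials. The output has degree at most $k_{0}\cdots k_{t}$ in $y$.

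If $\max_{j}|h_{j}^{s}|\leq B_{s}/2$ for all $s\leq t$, the two outputs are within $O(N^{-1/2})$ of each other. Otherwise, let $s$ be the first index at which this fails. The two versions of $h^{s}$ are still within $O(N^{-1/2})$, so the polynomial output is at most $\{N(1+|w|)\}^{Ck_{s}\cdots k_{t}}$ in norm. The $L^{4}$ norm of this bound is at most $\exp(Ck_{s}\cdots k_{t}\log N)=\exp(o(B_{s}^{2}))$. By (\ref{tail}), this case contributes $o(1)$ to the error. Lemma~\ref{lem_SE} and bounded convergence complete the proof.
\end{IEEEproof}

\begin{IEEEproof}[Part (b)]
Add independent noise of variance $\sigma'^{2}-\sigma^{2}$ to $y$, apply the posterior mean for the level $\sigma'$, and average over the added noise. By Jensen's inequality, the error of the resulting estimator $g(y)$ is at most the Bayes-optimal MSE for $\sigma'$.

Expand $g$ in Hermite polynomials under the reference law in which $y$ has independent centered Gaussian elements of variance $2\sigma^{2}$. Since $g$ is a Gaussian smoothing of a function bounded by $C\sqrt N$, its components of order above $K$ have total squared norm at most $CN\{2\sigma^{2}/(\sigma^{2}+\sigma'^{2})\}^{K}$. The density of $y$ relative to the reference law is at most $e^{CN}$, because $|Ax|\leq C\sqrt N$. Truncating at a large multiple of $N$ therefore changes the error by $o(1)$.
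\end{IEEEproof}

\begin{thebibliography}{99}
\bibitem{Cespedes14} J.~C\'espedes, P.~M. Olmos, M.~S\'anchez-Fern\'andez, and F.~Perez-Cruz, ``Expectation propagation detection for high-order high-dimensional MIMO systems,'' \emph{IEEE Trans. Commun.}, vol.~62, no.~8, 2014.
\bibitem{Ma17} J.~Ma and L.~Ping, ``Orthogonal AMP,'' \emph{IEEE Access}, vol.~5, 2017.
\bibitem{Rangan19} S.~Rangan, P.~Schniter, and A.~K. Fletcher, ``Vector approximate message passing,'' \emph{IEEE Trans. Inf. Theory}, vol.~65, no.~10, 2019.
\bibitem{Takeuchi17} K.~Takeuchi, ``Rigorous dynamics of expectation-propagation-based signal recovery from unitarily invariant measurements,'' in \emph{Proc. IEEE ISIT}, 2017; full version in \emph{IEEE Trans. Inf. Theory}, vol.~66, no.~1, 2020.
\bibitem{Takeda06} K.~Takeda, S.~Uda, and Y.~Kabashima, ``Analysis of CDMA systems that are characterized by eigenvalue spectrum,'' \emph{Europhys. Lett.}, vol.~76, no.~6, 2006.
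\bibitem{Krzakala12} F.~Krzakala, M.~M\'ezard, F.~Sausset, Y.~Sun, and L.~Zdeborov\'a, ``Probabilistic reconstruction in compressed sensing: Algorithms, phase diagrams, and threshold achieving matrices,'' \emph{J. Stat. Mech.}, P08009, 2012.
\bibitem{Celentano22} M.~Celentano and A.~Montanari, ``Fundamental barriers to high-dimensional regression with convex penalties,'' \emph{Ann. Statist.}, vol.~50, no.~1, 2022.
\bibitem{Maillard20} A.~Maillard, B.~Loureiro, F.~Krzakala, and L.~Zdeborov\'a, ``Phase retrieval in high dimensions: Statistical and computational phase transitions,'' in \emph{Proc. NeurIPS}, 2020.
\bibitem{Celentano20} M.~Celentano, A.~Montanari, and Y.~Wu, ``The estimation error of general first order methods,'' in \emph{Proc. COLT}, 2020.
\bibitem{Tan26} B.~Tan, A.~Yang, and C.~Rush, ``Spectral dependence of convex regularization: Fundamental limits under right-rotationally invariant designs,'' arXiv:2608.07432, 2026.
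\bibitem{Schramm22} T.~Schramm and A.~S. Wein, ``Computational barriers to estimation from low-degree polynomials,'' \emph{Ann. Statist.}, vol.~50, no.~3, 2022.
\bibitem{Sohn25} Y.~Sohn and A.~S. Wein, ``Sharp phase transitions in estimation with low-degree polynomials,'' in \emph{Proc. ACM STOC}, 2025.
\bibitem{Montanari25} A.~Montanari and A.~S. Wein, ``Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation,'' \emph{Probab. Theory Relat. Fields}, vol.~191, 2025.
\bibitem{Li26} Z.~Li, ``Almost sharp equivalence between approximate message passing and low-degree polynomials,'' arXiv:2609.06988, 2026.
\bibitem{Fu26} D.~Fu, C.~Jones, Y.~Sohn, and A.~S. Wein, ``Degree-$o(n)$ optimality of approximate message passing,'' arXiv:2611.35830, 2026.
\bibitem{Bresler25} G.~Bresler and A.~Harbuzova, ``Computational equivalence of spiked covariance and spiked Wigner models via Gram-Schmidt perturbation,'' arXiv:2503.02802, 2025.
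\bibitem{Meckes19} E.~S. Meckes, \emph{The Random Matrix Theory of the Classical Compact Groups}. Cambridge Univ. Press, 2019.
\bibitem{Bai10} Z.~Bai and J.~W. Silverstein, \emph{Spectral Analysis of Large Dimensional Random Matrices}, 2nd~ed. Springer, 2010.
\bibitem{Talagrand11} M.~Talagrand, \emph{Mean Field Models for Spin Glasses}, vol.~I. Springer, 2011.
\bibitem{Janson97} S.~Janson, \emph{Gaussian Hilbert Spaces}. Cambridge Univ. Press, 1997.
\end{thebibliography}
\end{document}
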